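\documentclass{amsart}

\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\numberwithin{equation}{section}
\numberwithin{theorem}{section}

\def\qed{$\;\;\square$}
\def\A{{\mathcal A}}
\def\AA{{\mathbb A}}
\def\C{{\mathbb C}}
\def\D{{\mathcal D}}
\def\HH{{\mathcal H}}
\def\M{{\mathcal M}}
\def\QQ{{\mathbb Q}}
\def\RR{{\mathcal R}}
\def\T{{\mathcal T}}
\def\U{{\mathcal U}}
\def\WW{{\mathcal W}}
\def\Z{{\mathbb Z}}
\def\hz{{\hat z}}
\def\hD{{\widehat{\mathcal D}}}
\def\hW{{\widehat W}}
\def\eps{\varepsilon}
\def\phhi{\varphi}
\def\ord{\operatorname{ord}}
\def\Gr{\operatorname{Gr}}

\begin{document}

\title{Cluster structures on $K$-theoretic Coulomb branches}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the $K$-theoretic Coulomb branch attached by Braverman, Finkelberg and Nakajima to a complex reductive group $G$ and a representation $N$. A conjecture attributed to Gaiotto predicts that this Poisson variety is a cluster variety. Earlier work treats quiver gauge theories without loops and a few other cases. In this paper we prove the conjecture for every connected reductive $G$ and every $N$, with the scaling action on $N$ included in the flavor symmetry. Both the coordinate ring and its quantization are upper cluster algebras. The initial quiver is the $Q$-system quiver of $G$, extended by one vertex for each nonzero dominant weight of $N^*$.
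\end{abstract}

\maketitle

\section{Introduction}

In \cite{GSV} Gekhtman, Shapiro and Vainshtein constructed an exotic cluster structure on $SL_n$ starting from a Poisson bracket. Their method is to look first for regular functions that form a log-canonical chart, and then to let the bracket dictate the rest of the structure. Two observations from that paper are important for us. The logarithm of a stable variable generates a toric action, and a function that is log-canonical with a given one is controlled by its lowest term in a suitable filtration.

We apply this approach to another family of Poisson varieties. Let $G$ be a connected complex reductive group and $N$ a finite-dimensional representation. Braverman, Finkelberg and Nakajima \cite{BFN} defined a convolution algebra $\A(G,N)$ whose spectrum is the {\em $K$-theoretic Coulomb branch\/} of $(G,N)$. Loop rotation provides a quantization. Examples include relativistic Toda phase spaces, multiplicative slices in affine Grassmannians \cite{FT}, and spherical double affine Hecke algebras of $GL_n$ \cite{BEF}. The theory of line operators \cite{GMN} suggests that all these algebras are of cluster nature. This is known as Gaiotto's conjecture, see \cite{Fin, SS}. Candidate quivers were proposed on physical grounds in \cite{BPS}, and a categorical version of the conjecture is discussed in \cite{CW2}.

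Cautis and Williams \cite{CW1} settled the case $G=GL_n$, $N=0$. Schrader and Shapiro \cite{SS} treated gauge theories defined by quivers without loops; there $G$ is a product of general linear groups and $N$ is built from fundamental and bifundamental representations. For the adjoint representation of $GL_2$ see \cite{DKSS}. For $N=0$ and $G$ of any Dynkin type, Kato \cite{Ka} found Darboux coordinates on a localization of $\A(G,0)$ using semi-infinite flag manifolds. To the best of our knowledge, the conjecture has remained open in general, and in particular for quivers with loops and for orthogonal, symplectic and exceptional groups with matter.

In this paper we prove the conjecture for all pairs $(G,N)$, in the classical and in the quantum setting. As in \cite{Te, CW2}, we keep track of the scaling action on $N$. The Coulomb branch without this parameter is a fiber of the resulting affine cluster variety. The parameter is not needed if no nonzero weight of $N$ is proportional to a root. The proof is uniform and does not use minuscule coweights.

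In Section~\ref{prel} we recall the definitions and quote the two results on which we rely. In Section~\ref{main} we describe the initial seed, state the main theorem, and deduce it from four intermediate statements. The log-canonical chart is constructed in Section~\ref{chart}. Section~\ref{pure} treats the case $N=0$ by means of toric actions, and Section~\ref{matter} adds the representation. The last section lists some questions that remain open.

\section{Cluster structures and Coulomb branches}
\label{prel}

We write $[r]$ for $\{1,\dots,r\}$. Let $F$ be a complex torus. The {\em ground ring\/} is $\AA=\C[q^{\pm1/d}][F]$ in the {\em quantum case}, where $d$ is a sufficiently divisible integer. In the {\em classical case\/} it is $\AA=\C[F]$, and all powers of $q$ are set to~$1$. Statements refer to both cases unless one is specified. For $n<0$, a product $\prod_{s=1}^n g(s)$ means $\prod_{s=n+1}^0 g(s)^{-1}$.

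We use cluster structures in the form of Fock and Goncharov \cite{FG}, with coefficients. Let $\Lambda$ be a lattice with an integral skew-symmetric form $\Omega$. A {\em chart\/} is an $\AA$-linearly independent family $X^v$, $v\in\Lambda$, of elements of a skew field such that
$$
X^uX^v=q^{\Omega(u,v)/2}X^{u+v}.
$$
Its span is denoted $\T$. The classical limit of this relation is the log-canonical bracket $\{X^u,X^v\}=\Omega(u,v)X^{u+v}$. A {\em seed\/} $\Sigma$ is a chart together with finitely many monomials $M_k=c_kX^{v_k}$, $c_k\in\AA^\times$. Its {\em quiver\/} has $\Omega(v_k,v_l)$ arrows $k\to l$ whenever this number is positive.

Put $(M)_n=\prod_{s=1}^n(1+q^{s-1/2}M)$. The {\em mutation\/} in direction $k$ produces the chart and the monomials
$$
X'^{\,v}=(M_k)_{\Omega(v,v_k)}X^v,\qquad M'_k=M_k^{-1},\qquad M'_l=c_lc_k^{n_l}X'^{\,v_l+n_lv_k}\quad(l\ne k),
$$
where $n_l=\max(0,\Omega(v_k,v_l))$. Let $\T_k$ be the span of the new chart. Grade $\T$ by $\Omega(\cdot,v_k)$. Then for $c\in\T$,
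\begin{equation}\label{crit}
\begin{gathered}
c\in\T_k\ \text{ if and only if, for every $n>0$,}\\
\text{the component of $c$ of degree $n$ lies in $(M_k)_n\T$.}
\end{gathered}
\end{equation}
The {\em upper cluster algebra\/} $\U(\Sigma)$ is the intersection of the spans of all charts obtained by iterated mutation. In the classical case it is the ring of regular functions on the cluster variety glued from the corresponding tori.

\begin{theorem}[{\cite[Cor.~1.9]{BFZ}, \cite[Thm.~5.1]{BZ}}]\label{laurent}
Suppose that $c_k=\pm q^{s_k}m_k$, where $m_k$ are characters of $F$, and that the pairs $(v_k,m_k)$ are linearly independent over $\Z$. Then $\U(\Sigma)=\T\cap\bigcap_k\T_k$.
\end{theorem}

To pass to the language of the cited papers, include the characters of $F$ in $\Lambda$ and rescale the chart so that $c_k=1$. Next, adjoin free generators $f_k$ to $\Lambda$, and extend $\Omega$ to a rational form with $\Omega(v_l,f_k)=\delta_{kl}$. Take $X^{f_k}$ as cluster variables, and take the monomials given by a basis of $\bigcap_l v_l^\perp$ as invertible stable variables. This is a seed of full rank in the sense of \cite{BFZ,BZ}, and its Laurent rings are the spans defined above. The original algebras are the components of degree zero in the grading by the new generators.

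We now turn to Coulomb branches. Let $P$ and $P^\vee$ be the character and cocharacter lattices of a maximal torus $T\subset G$. Let $Q$ and $Q^\vee$ be the root and coroot lattices, and $W$ the Weyl group. Simple roots and coroots are $\alpha_i$, $\alpha_i^\vee$, and fundamental weights and coweights are $\omega_i$, $\omega_i^\vee$, $i\in[r]$. Put $\rho=\sum\omega_i$ and $Q^\vee_+=\sum\Z_{\ge0}\alpha_i^\vee$. For a weight $\mu$ and a coweight $\lambda$ we write $\mu_i=\langle\mu,\alpha_i^\vee\rangle$ and $\lambda_i=\langle\alpha_i,\lambda\rangle$. The stabilizer of $\lambda$ in $W$ is $W_\lambda$.

The group $\hW=P^\vee\rtimes W$ acts on $\AA[P]$, the translation $t_\nu$ sending $e^\mu$ to $q^{\langle\mu,\nu\rangle}e^\mu$. For an affine root $\beta=\alpha+n\delta$ put $e^\beta=q^ne^\alpha$ and $\bar\beta=\alpha$. It is positive if $n>0$, or if $n=0$ and $\alpha>0$. Let $R$ be the localization of $\AA[P]$ at all $1-e^\beta$. In $R\rtimes\hW$ we write $z^\nu$ for $t_\nu$, and we put $\D=\bigoplus_\nu Rz^\nu$. The {\em Demazure operators\/} are
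$$
D_\beta=(1-e^{-\beta})^{-1}+(1-e^{\beta})^{-1}s_\beta.
$$
Let $v=s_{\gamma_1}\cdots s_{\gamma_\ell}\pi$ be a reduced decomposition, with $\gamma_k$ simple affine roots and $\pi$ of length zero. Then $D_v=D_{\gamma_1}\cdots D_{\gamma_\ell}\pi$ depends only on $v$, and $\HH=\bigoplus_v\AA[P]D_v$ is a ring \cite{KK}.

Let $\eps=D_{w_0}$, where $w_0$ is the longest element of $W$. This is the Weyl character operator, so $w\eps=\eps$ for $w\in W$, and $\eps a\eps=a\eps$ for $a\in\D^W$. Each element of $(R\rtimes\hW)\eps$ equals $a\eps$ for a unique $a\in\D$. Hence
$$
A=\{a\in\D^W: a\eps\in\HH\eps\}
$$
is an algebra, and $A\eps=\eps\HH\eps$. We will use the normalized translations
$$
\hz^\nu=\prod_{\alpha>0}\prod_{s=1}^{\langle\alpha,\nu\rangle}(1-q^{s-1}e^\alpha)^{-1}\,z^\nu,\qquad \hz^\nu\hz^{\nu'}=\hz^{\nu+\nu'}.
$$
A total order on the group $P^\vee$ is {\em admissible\/} if all $\alpha_i^\vee$ are positive. The {\em leading term\/} of $\sum f_\nu\hz^\nu$ is its nonzero term with the largest $\nu$. Unless stated otherwise, we use an admissible order that refines the function $\langle\rho,\cdot\rangle$.

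Let the {\em flavor torus\/} $F$ act on $N$, commuting with $G$. Let $\RR$ be the space of pairs $[g,s]\in G((t))\times^{G[[t]]}N[[t]]$ with $gs\in N[[t]]$. The algebra $\A(G,N)$ is the $G[[t]]\times F$-equivariant $K$-group of $\RR$ with the convolution product and with scalars extended to $\AA$. In the quantum case it is also equivariant under loop rotation. Let $\WW$ be the multiset of weights $(\chi,m)$ of $T\times F$ in $N^*$ with $\chi\ne0$, and put
$$
E_\nu=\prod_{\substack{(\chi,m)\in\WW\\ \langle\chi,\nu\rangle>0}}\ \prod_{s=1}^{\langle\chi,\nu\rangle}(1-q^sme^\chi).
$$
The following abelianization theorem is all that we need from geometry.

\begin{theorem}[{\cite[Rem.~3.9(3), Sects.~5 and 6(i)]{BFN}; see also \cite[Sect.~8]{FT}}]\label{bfn}
There is an embedding of $\AA$-algebras $\A(G,N)\subset A$ such that

{\rm (i)} the coefficient of $z^\nu$ in any element of $\A(G,N)$ lies in $E_\nu R$;

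{\rm (ii)} for any dominant $\lambda$ and nonzero $f\in\AA[P]^{W_\lambda}$, some element of $\A(G,N)$ has the leading term $fE_\lambda\hz^\lambda$.
\end{theorem}

The embedding is the restriction to the zero section over the affine Grassmannian $\Gr_G$, followed by localization to the points $t^\nu$. By \cite{KK}, localization identifies the torus-equivariant $K$-group of $\Gr_G$ with $\HH\eps$. The symbols $e^\mu$, $m$ and $q$ stand for the classes of the dual characters. With this convention $E_\nu$ is, up to a unit, the Euler class of $t^\nu N[[t]]/(t^\nu N[[t]]\cap N[[t]])$. Part (i) comes from the comparison with $\A(T,N)$, and part (ii) from the filtration by $G[[t]]$-orbits. The embedding respects the grading by $P^\vee/Q^\vee=\pi_0(\Gr_G)$.

\section{Main results}
\label{main}

We take the conjecture in the following form.

\begin{conjecture}\label{gaiotto}
For any $G$ and $N$, and a suitable flavor torus, the Poisson algebra $\A(G,N)$ and its quantization are upper cluster algebras.
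\end{conjecture}

To describe the initial seed, put $\Lambda=P\oplus P^\vee$ and
$$
\Omega\bigl((\mu,\lambda),(\mu',\lambda')\bigr)=\langle\mu',\lambda\rangle-\langle\mu,\lambda'\rangle.
$$
Write $p^\mu=X^{(\mu,0)}$ and $x^\lambda=X^{(0,\lambda)}$, so that $x^\lambda p^\mu=q^{\langle\mu,\lambda\rangle}p^\mu x^\lambda$. Define $a_i=(0,-\alpha_i^\vee)$ and $b_i=(-\alpha_i,\alpha_i^\vee)$. The seed $\Sigma(G,N)$ has the monomials
\begin{equation}\label{seed}
\begin{gathered}
M_{a_i}=-q^{1/2}X^{a_i},\qquad M_{b_i}=-q^{-1/2}X^{b_i},\qquad i\in[r],\\
M_{\chi,m}=-q^{1/2}m\,p^\chi,\qquad (\chi,m)\in\WW,\quad \chi\text{ dominant}.
\end{gathered}
\end{equation}
The last family is taken with multiplicities. With $C_{ij}=\langle\alpha_j,\alpha_i^\vee\rangle$ we have
$$
\Omega(a_i,a_j)=0,\qquad \Omega(a_i,b_j)=C_{ij},\qquad \Omega(b_i,b_j)=C_{ji}-C_{ij}.
$$
Thus the first $2r$ vertices span the $Q$-system quiver of \cite{DK}. A vertex $(\chi,m)$ has $\chi_i$ arrows to $a_i$ and $\chi_i$ arrows from $b_i$, and no other arrows. For example, the adjoint representation of $SL_2$ gives the Markov quiver.

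The main result of this paper is the following.

\begin{theorem}\label{true}
Let $G$ be a connected reductive group and $N$ a representation of $G\times F$. Assume that
\begin{equation}\label{hyp}
m\ne1\quad\text{for all $(\chi,m)\in\WW$ with $\chi$ proportional to a root.}
\end{equation}
Then $\A(G,N)=\U(\Sigma(G,N))$, both in the quantum and in the classical case.
\end{theorem}

Condition \eqref{hyp} holds whenever $F$ contains the scalars. Hence Conjecture~\ref{gaiotto} is true for all $(G,N)$, with $F=\C^*$. The Poisson bracket on the Coulomb branch is by definition the classical limit of the commutator, so it is log-canonical in every chart.

The first two steps of the proof concern only the algebra $A$, and for them it is convenient to {\em enlarge the lattices}. Replace $P$ by $\bigoplus\Z\omega_i\oplus P_0$, where $P_0$ is the projection of $P$ to the space of $W$-invariants, and replace $P^\vee$ by $\bigoplus\Z\omega_i^\vee\oplus P_0^\vee$ in the same way. The pairing becomes rational, but $\D$, $\HH$, $A$, $\T$, $\T_{a_i}$ and $\T_{b_i}$ still make sense. All of them are graded by $P/Q\times P^\vee/Q^\vee$, and the original algebras are the sums of the components whose degrees come from the original lattices. So it suffices to prove Theorems~\ref{logcan} and~\ref{puregauge} for the enlarged lattices.

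For a dominant $\lambda$ and $f\in\AA[P]^{W_\lambda}$ define $[\lambda,f]\in\D$ by
$$
[\lambda,f]\,\eps=D_{t_\lambda}f\eps.
$$
Left multiplication by $D_{\alpha_i}$ fixes the right hand side. Indeed, if $\lambda_i>0$, then $s_it_\lambda<t_\lambda$, and if $\lambda_i=0$, then $D_{\alpha_i}$ commutes with $D_{t_\lambda}$ and with $f$. Therefore $[\lambda,f]\in A$. The initial cluster consists of the elements
$$
\phhi_i=[\omega_i^\vee,1],\qquad \psi_i=[\omega_i^\vee,e^{-\omega_i}],\qquad i\in[r],
$$
together with the units $e^\mu$, $\mu\in P_0$, and $z^\lambda$, $\lambda\in P_0^\vee$.

\begin{theorem}\label{logcan}
There is a chart in the skew field of fractions of $A$ with $x^{\omega_i^\vee}=\phhi_i$ and $x^{\omega_i^\vee}p^{-\omega_i}=\psi_i$, and with $p^\mu=e^\mu$, $x^\lambda=z^\lambda$ for $\mu\in P_0$, $\lambda\in P^\vee_0$. Its span $\T$ contains $A$.
\end{theorem}This chart is a close relative of the coordinates in \cite{Ka}. We give an independent elementary construction.

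\begin{theorem}\label{puregauge}
$A=\T\cap\bigcap_{i\in[r]}(\T_{a_i}\cap\T_{b_i})$.
\end{theorem}

For the other two steps we return to the original lattices. We allow $\WW$ to be any $W$-invariant finite multiset of pairs $(\chi,m)$, $\chi\ne0$, that satisfies \eqref{hyp}. It need not come from a representation. Formulas \eqref{seed} define a seed $\Sigma(\WW)$, and we put
$$
A(\WW)=\Bigl\{\sum f_\nu z^\nu\in A:\ f_\nu\in E_\nu R\ \text{ for all }\nu\Bigr\}.
$$

\begin{theorem}\label{lift}
For any dominant $\lambda$ and nonzero $f\in\AA[P]^{W_\lambda}$, some element of $A(\WW)$ has the leading term $fE_\lambda\hz^\lambda$. Any such elements, chosen for all $\lambda$ and $f$ and homogeneous with respect to $P^\vee/Q^\vee$, span $A(\WW)$ over $\AA$.
\end{theorem}

By Theorem~\ref{bfn}, it follows that $\A(G,N)=A(\WW)$. This description of the Coulomb branch is essentially due to Teleman \cite{Te}.

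For a primitive $\chi\in P$ let $\WW_\chi$ be the part of $\WW$ formed by the pairs $(l\chi,m)$, $l>0$. If $\chi$ is dominant, there are no arrows between the corresponding vertices. Mutate once at each of them, and denote the span of the resulting chart by $\T_\chi$.

\begin{theorem}\label{transfer}
$A(\WW)=A\cap\bigcap_\chi\T_\chi$, where $\chi$ runs over the primitive dominant weights.
\end{theorem}

{\bf Proof of Theorem~\ref{true}:} Theorems~\ref{puregauge} and~\ref{transfer} give $\U(\Sigma(\WW))\subset A(\WW)$.

To prove the opposite inclusion, split $\WW$ into $W$-orbits. Let $\WW'$ be obtained by replacing the character $m$ on each orbit by an independent variable, and let $\AA'$ be the corresponding ground ring. By the same two theorems and \eqref{crit}, $A(\WW')$ lies in $\T$ and in the spans of all adjacent charts. The seed $\Sigma(\WW')$ satisfies the assumptions of Theorem~\ref{laurent}. Hence $A(\WW')=\U(\Sigma(\WW'))$.

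Consider the specialization $\AA'\to\AA$. The expansions of an element in two adjacent charts differ, in each degree $n$, by the factor $(M_k)_n$, and this relation survives specialization. So $\U(\Sigma(\WW'))$ is mapped into $\U(\Sigma(\WW))$. By Theorem~\ref{lift}, the image of $A(\WW')$ spans $A(\WW)$. Therefore $A(\WW)\subset\U(\Sigma(\WW))$.
\qed

\section{The initial cluster}
\label{chart}

We start with the standard description of the leading terms of $A$. It is valid both for the original and for the enlarged lattices.

\begin{lemma}\label{lead}
{\rm (i)} The element $[\lambda,f]$ is supported in $\lambda-Q^\vee_+$, and its term with exponent $\lambda$ is $\hz^\lambda f$.

{\rm (ii)} The leading term of any nonzero $a\in A$ has the form $f\hz^\lambda$ with $\lambda$ dominant and $f\in\AA[P]^{W_\lambda}$.
\end{lemma}

{\bf Proof:} Let $v_\nu$ be the shortest element of $t_\nu W$, and $\nu^+$ the dominant conjugate of $\nu$. The elements $D_{v_\nu}\eps$ form a basis of $\HH\eps$ over $\AA[P]$. The element $D_{v_\nu}\eps$ involves $z^\nu$, and it involves $z^{\nu'}$ only if $v_{\nu'}\le v_\nu$ in the Bruhat order. This inequality implies $\nu'^+\in\nu^+-Q^\vee_+$. If $\lambda$ is dominant, then $v_\lambda=t_\lambda$ is the greatest of all $v_\nu$, $\nu\in W\lambda$. The positive affine roots made negative by $t_\lambda^{-1}$ are $\alpha+n\delta$ with $\alpha>0$, $0\le n<\langle\alpha,\lambda\rangle$. This gives (i).

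Write $a\eps=\sum g_\nu D_{v_\nu}\eps$, and let $\lambda$ be the largest of the $\nu^+$ with $g_\nu\ne0$. Choose $\nu\in W\lambda$ with $g_\nu\ne0$ and $v_\nu$ maximal. Then $z^\nu$ occurs in $a$, and hence so does $z^\lambda$. It can come only from $D_{t_\lambda}\eps$, so the leading term is $g_\lambda\hz^\lambda$. It is $W_\lambda$-invariant, and so is $\hz^\lambda$.
\qed

A class modulo $Q^\vee$ contains only finitely many dominant coweights below a given one. We will use this to argue by induction on the leading exponent. For instance, the elements $[\lambda,f]$ span $A$.

From now until the end of Section~\ref{pure} the lattices are enlarged. Let $|\mu|\in\Z$ be the pairing of $\mu\in P$ with the sum of the positive coroots. For a nonzero $f\in\AA[P]$ let $\ord f$ and $\deg f$ be the smallest and the largest value of $|\mu|$ on its support. Both functions extend additively to $R\setminus\{0\}$. For a nonzero $a=\sum f_\nu\hz^\nu\in\D$ put
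$$
\ord a=\min_\nu\ord f_\nu,\qquad \deg a=\max_\nu\deg f_\nu.
$$
Expand each $f_\nu$ as a series in increasing $|\mu|$. The {\em symbol\/} $\sigma(a)$ is the sum of all resulting terms $ce^\mu\hz^\nu$ with $|\mu|=\ord a$. It is a finite sum with coefficients in $\AA$. The monomials $e^\mu\hz^\nu$ span a domain, so $\ord$ and $\deg$ are additive on products and $\sigma$ is multiplicative.

By Lemma~\ref{lead}(ii), one coefficient of a nonzero $a\in A$ is a nonzero Laurent polynomial. Hence
\begin{equation}\label{width}
\ord a\le\deg a\qquad\text{for all nonzero }a\in A.
\end{equation}
The initial cluster is singled out by equality in \eqref{width}.

\begin{lemma}\label{thin}
Let $a=[\omega_i^\vee,e^\mu]$, where $\mu=0$ or $\mu=-\omega_i$. Then $\ord a=\deg a=|\mu|$ and $\sigma(a)=\hz^{\omega_i^\vee}e^\mu$.
\end{lemma}

{\bf Proof:} For $v\in\hW$ let $\iota(v)$ be the sum of $\bar\beta$ over the positive affine roots $\beta$ with $v^{-1}\beta<0$. For a simple affine root $\gamma$ we have $\iota(vs_\gamma)=\iota(v)+\overline{v\gamma}$, and right multiplication by an element of length zero does not change $\iota$. Moreover,
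$$
\iota(t_\nu)=\sum_{\alpha>0}\langle\alpha,\nu\rangle\alpha,\qquad \iota(t_\nu u)=\iota(t_\nu)+\rho-u\rho\quad(u\in W).
$$
By the definition of $\hz^\nu$, we have $\ord z^\nu=0$ and $\deg z^\nu=|\iota(t_\nu)|$. Besides,
$$
\ord(1-e^\beta)^{-1}=\max(0,-|\bar\beta|),\qquad \deg(1-e^\beta)^{-1}=\min(0,-|\bar\beta|).
$$

Put $\lambda=\omega_i^\vee$ and expand $D_{t_\lambda}=D_{\gamma_1}\cdots D_{\gamma_\ell}\pi$. A term is given by the set $J\subset[\ell]$ of the factors in which the reflection is chosen. Let $\beta_k$ be the image of $\gamma_k$ under the product of the reflections chosen before the $k$th factor. Write the product of all chosen reflections and $\pi$ as $t_\nu u$, $u\in W$. The contribution of $J$ to $a$ is
$$
a_J=\prod_{k\in J}(1-e^{\beta_k})^{-1}\prod_{k\notin J}(1-e^{-\beta_k})^{-1}\;z^\nu e^{u\mu},
$$
and $\sum_{k\in J}\bar\beta_k=\iota(t_\nu u)$. Since $\mu+\rho$ is dominant,
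$$
\deg a_J\le-|\iota(t_\nu u)|+|\iota(t_\nu)|+|u\mu|=|u(\mu+\rho)|-|\rho|\le|\mu|.
$$

Since $-\mu$ is dominant, $|u\mu|\ge|\mu|$. Suppose that $J\ne[\ell]$, and let $k$ be the first index outside $J$. Then $\beta_k$ is a positive affine root made negative by $t_\lambda^{-1}$, so $\bar\beta_k>0$. Hence $\ord a_J\ge|u\mu|+|\bar\beta_k|>|\mu|$. Finally, $a_{[\ell]}=\hz^\lambda e^\mu$. This determines $\ord a$ and $\sigma(a)$, and $\deg a=|\mu|$ by \eqref{width}.
\qed

{\bf Proof of Theorem~\ref{logcan}:} Let $\M$ be the multiplicative monoid generated by $\phhi_i$, $\psi_i$, the units $e^\mu$, $z^\lambda$ with $\mu\in P_0$, $\lambda\in P_0^\vee$, and $\AA^\times$. By Lemma~\ref{thin}, $\ord=\deg$ on $\M$. If two elements of $\M$ have the same symbol, then they are equal, since otherwise their difference would violate \eqref{width}. So the generators of $\M$ obey the same commutation relations as their symbols.

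The exponents of these symbols are $(0,\omega_i^\vee)$ and $(-\omega_i,\omega_i^\vee)$. Together with a basis of $P_0\oplus P_0^\vee$ they form a basis of $\Lambda$. We thus obtain elements $X^v$ with the required relations. They are linearly independent, since the leading term of each element of $\M$ is its symbol.

We prove that a nonzero $a\in A$ lies in $\T$ by induction on the nonnegative integer $\deg a-\ord a$. Choose $g\in\M$ such that each monomial of $\sigma(ga)$ is the symbol of an element of $\M$. Let $b$ be the corresponding linear combination of these elements, so that $\sigma(b)=\sigma(ga)$ and $\deg b=\ord(ga)$. Then either $ga=b$, or
$$
\ord(ga-b)>\ord(ga),\qquad \deg(ga-b)\le\deg(ga).
$$
In both cases $ga-b\in\T$, and hence $a\in\T$.
\qed

Let $\hD$ be the ring of series $\sum f_\nu\hz^\nu$, $f_\nu\in R$, supported in finite unions of cones $\lambda-Q^\vee_+$. By Lemma~\ref{lead}(i), $\phhi_i$ and $\psi_i$ are invertible in $\hD$. Thus $\T\subset\hD$, and
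\begin{equation}\label{triang}
p^\mu x^\lambda=e^\mu\hz^\lambda+\bigl(\text{terms with exponents in }\lambda-(Q^\vee_+\setminus\{0\})\bigr).
\end{equation}
For $f=\sum c_\mu e^\mu$ we write $f(p)=\sum c_\mu p^\mu$. By \eqref{triang}, the leading term of $\sum f_\nu(p)x^\nu$ is that of $\sum f_\nu\hz^\nu$, for any admissible order.

Given a dominant weight $\chi$, we call $\langle\chi,\nu\rangle$ the {\em level\/} of $\hz^\nu$ and of $x^\nu$. The highest level occurring in an element of $\T$ is the same in its two expansions.

\begin{lemma}\label{level}
Let $\chi$ be a dominant weight.

{\rm (i)} If $\lambda_j=0$ for all $j$ with $\chi_j=0$, then $[\lambda,f]=\hz^\lambda f+(\text{terms of lower level})$.

{\rm (ii)} If $\mu_j=\nu_j=0$ for all $j$ with $\chi_j=0$, then $p^\mu x^\nu=e^\mu\hz^\nu+(\text{terms of lower level})$.
\end{lemma}

{\bf Proof:} Let $\lambda-\beta$ be an exponent of $[\lambda,f]$ of the same level as $\lambda$. Then $\beta$ is a nonnegative combination of the $\alpha_j^\vee$ with $\chi_j=0$. The longest element of the corresponding parabolic subgroup fixes $\lambda$ and sends $\beta$ to $-Q^\vee_+$. The support of $[\lambda,f]$ is $W$-invariant, so $\beta=0$. This proves (i). In (ii), $p^\mu x^\nu$ involves only those $\phhi_j^{\pm1}$, $\psi_j^{\pm1}$ for which $\chi_j>0$, and (i) applies to them.
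\qed

\section{Relation between $A$ and the upper cluster algebra}
\label{pure}

Fix $i\in[r]$ and omit it from the notation $\alpha_i$, $\omega_i$, $s_i$, $a_i$, $b_i$, $\phhi_i$, $\psi_i$. Put $\U_i=\T\cap\T_a\cap\T_b$. The two gradings that appear in \eqref{crit} are
$$
\Omega((\mu,\lambda),a)=\mu_i,\qquad \Omega((\mu,\lambda),b)=-\lambda_i-\mu_i.
$$
Let $\Lambda_i\subset\Lambda$ be their common kernel. We treat the monomials $X^v$, $v\in\Lambda_i$, as stable variables.

By a {\em line\/} we mean a coset $\lambda+\QQ\alpha^\vee$. Each element of $\T$ is the sum of its {\em line components}, obtained by grouping the exponents of $x$ into lines. By \eqref{crit}, $\U_i$ contains the line components of its elements. The {\em top term\/} of an element supported on one line is its term $f(p)x^\lambda$ with the largest $\lambda_i$. We call this term {\em good\/} if $\lambda_i>0$, or if $\lambda_i=0$ and $f$ is $s$-invariant.

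Consider the rank one Toda Hamiltonian
$$
H=p^{-\omega}+(1-qx^{-\alpha^\vee})p^{\alpha-\omega}=(1-X^{-b})p^{-\omega}+p^{\alpha-\omega}.
$$
Since $(M_a)_1=1-qx^{-\alpha^\vee}$ and $(M_b)_1=1-X^b$, these two expressions show that $H\in\U_i$. Let $S\subset\U_i$ be the subalgebra generated by $H$, $\phhi$, $\psi$ and $X^v$, $v\in\Lambda_i$.

\begin{lemma}\label{good}
{\rm (i)} Every good term is the top term of an element of $S$ supported on one line.

{\rm (ii)} The top term of any nonzero $c\in\U_i$ supported on one line is good.
\end{lemma}

{\bf Proof:} The top term of $H$ is $h(p)$, where $h=e^{-\omega}+e^{\alpha-\omega}$. The ring $\AA[P]^s$ is generated by $h$ and the $e^\mu$ with $\mu_i=0$, and $\AA[P]=\AA[P]^s\oplus e^{-\omega}\AA[P]^s$. Since $\phhi=x^{\omega^\vee}$ and $\psi=x^{\omega^\vee}p^{-\omega}$, this gives (i).

Suppose that the top term $f(p)x^\lambda$ of $c$ is not good. If $\lambda_i=0$, subtract an element of $S$ so that $f\ne0$ involves only weights with $\mu_i<0$. Then every exponent $v$ of $c$ satisfies
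\begin{equation}\label{half}
\Omega(v,a)+\Omega(v,b)\ge0,\quad\text{with $\Omega(v,a)<0$ in the case of equality.}
\end{equation}
Let $k$ and $n$ be the maxima of $\Omega(v,a)$ and $\Omega(v,b)$ over the exponents of $c$. By \eqref{half}, at least one of them is positive.

Let $k>0$. By \eqref{crit}, the component of $c$ with $\Omega(\cdot,a)=k$ is divisible by $(M_a)_k$. So it has exponents $v$ and $v+la$ with $l\ge k$. As $\Omega(a,b)=2$, we get
$$
0\le\Omega(v,a)+\Omega(v,b)\le k+(n-2k),
$$
and hence $n\ge k$. In the same way, $n>0$ implies $k\ge n$. Therefore $k=n>0$. The exponent $v$ found above then gives equality in \eqref{half} with $\Omega(v,a)>0$, a contradiction.
\qed

The next lemma is the place where the toric action generated by the stable variables is used. It shows that the exchange relations, computed to the leading order, acquire no corrections.

\begin{lemma}\label{incl}
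$A\subset\U_i$.
\end{lemma}

{\bf Proof:} The spanning elements $[\lambda,f]$, their expansions in $\T$, and the conditions \eqref{crit} all specialize to $q=1$. So it is enough to consider the quantum case. Extend the scalars to the field of fractions of $\AA$. This does not affect \eqref{crit}, since the extreme coefficients of $(M)_n$ are units. Let $B\subset\T$ be the subalgebra generated by $A$ and $X^v$, $v\in\Lambda_i$. We will prove that $B=S$.

The algebra $B$ is stable under conjugation by $p^\mu$ with $\mu_i=0$. Since $q$ is a variable, the joint eigenspaces of these conjugations consist of the elements supported on one line. Hence $B$ contains the line components of its elements.

Define levels by the weight $\rho-\omega$; they are preserved by $s$. By Lemma~\ref{level}(i), the inverses of $\phhi_j$ and $\psi_j$, $j\ne i$, are $s$-invariant series with finitely many terms on each level. Therefore all elements of $B$ are $s$-invariant series. If such a series has the leading term $f\hz^\lambda$, then $s\lambda\le\lambda$, so $\lambda_i\ge0$. If $\lambda_i=0$, then $\hz^\lambda$ is $s$-invariant, and hence so is $f$. Thus every nonzero element of $B$ supported on one line has a good top term.

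Let us check that $H\in B$. Put $\lambda=\sum_{j\ne i}\omega_j^\vee$ and $g=x^{-\lambda}[\lambda,h]\in B$. By Lemma~\ref{level}, $g=h+(\text{terms of negative level})$ in $\hD$. By Lemma~\ref{lead}(i) and $s$-invariance, the parts of highest level in $\phhi$ and $\psi$ are
$$
\bar\phhi=u+u',\qquad \bar\psi=ue^{-\omega}+u'e^{\alpha-\omega},
$$
where
$$
u=\hz^{\omega^\vee},\qquad u'=s(u)=\frac1{(1-e^{-\alpha})(1-q^{-1}e^\alpha)}\,\hz^{\omega^\vee-\alpha^\vee}.
$$
The element $\zeta=\hz^{2\omega^\vee-\alpha^\vee}$ commutes with $e^\alpha$, and
$$
uu'=\frac{\zeta}{(1-q^{-1}e^{-\alpha})(1-e^\alpha)},\qquad u'u=\frac{\zeta}{(1-e^{-\alpha})(1-q^{-1}e^\alpha)}.
$$
Put $\kappa=\langle\omega,\omega^\vee\rangle$ and $\xi=ue^{\omega}+u'e^{\omega-\alpha}$. Then
\begin{align*}
q^{-\kappa}\bar\psi\xi-\bar\phhi^2&=uu'(q^{-1}e^{-\alpha}-1)+u'u(q^{-1}e^\alpha-1)\\
&=-\Bigl(\frac1{1-e^\alpha}+\frac1{1-e^{-\alpha}}\Bigr)\zeta=-\zeta.
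\end{align*}
Since $\bar\phhi h=\bar\psi+\xi e^{\alpha-2\omega}$, we obtain
$$
\bar\psi\bar\phhi h=\bar\psi^2+q^\kappa(\bar\phhi^2-\zeta)e^{\alpha-2\omega}.
$$
On the other hand, the definition of $H$ gives the following identity in $\T$:
$$
\psi\phhi H=\psi^2+q^\kappa(\phhi^2-x^{2\omega^\vee-\alpha^\vee})p^{\alpha-2\omega}.
$$
By Lemma~\ref{level}(ii), the series $\psi\phhi g$ and $\psi\phhi H$ have the same part of highest level. So $g-H$ has only terms of negative level. Therefore $H$ is a line component of $g$, and $H\in B$.

We have shown that $S\subset B$. Take an element of $B$ supported on one line, and cancel its top term by Lemma~\ref{good}(i). The result again lies in $B$, and the integer $\lambda_i$ of its top term is smaller. As this integer is nonnegative, we reach zero after finitely many steps. Hence $B=S\subset\U_i$.
\qed

{\bf Proof of Theorem~\ref{puregauge}:} One inclusion is Lemma~\ref{incl}. Conversely, let $c\ne0$ lie in $\T\cap\bigcap_i\U_i$. We may assume that $c$ is homogeneous with respect to $P^\vee/Q^\vee$. For every $i$, its leading term $f(p)x^\lambda$ is the top term of one of its line components. By Lemma~\ref{good}(ii), $\lambda$ is dominant and $f$ is $W_\lambda$-invariant. By Lemma~\ref{lead}(i), a homogeneous element of $A$ has the same leading term. Subtract it and use induction on $\lambda$.
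\qed

\section{Adding the representation}
\label{matter}

In this section we work with the original lattices. The rings $\AA[P]$ and $R$ are factorial. Two binomials of the form $1-(\text{monomial})$ have a common factor only if the exponents of the monomials are proportional. So by \eqref{hyp}, $E_\nu$ is coprime to all $1-e^\beta$. Consequently,
\begin{equation}\label{coprime}
ER\cap\AA[P]=E\,\AA[P]\qquad\text{for any divisor $E$ of $E_\nu$ in $\AA[P]$.}
\end{equation}

The next proof adapts Webster's description of Coulomb branches by paths crossing walls \cite{We}. We include it because $\WW$ need not come from a representation.

{\bf Proof of Theorem~\ref{lift}:} By Lemma~\ref{lead}(ii) and \eqref{coprime}, the leading term of any nonzero element of $A(\WW)$ has the form $fE_\lambda\hz^\lambda$ with $\lambda$ dominant and $f\in\AA[P]^{W_\lambda}$. So the second claim follows from the first by induction on the leading exponent.

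View $\chi+n\delta$ as the affine function $\langle\chi,\xi\rangle+n$ on $P^\vee\otimes\mathbb R$. Accordingly, $t_\nu$ acts on this space by $\xi\mapsto\xi-\nu$. For two points $\xi$, $\xi'$ put
$$
E(\xi,\xi')=\prod(1-q^nme^\chi),
$$
where the product is over all $(\chi,m)\in\WW$ and $n\in\Z$ with
$$
\langle\chi,\xi\rangle+n>\tfrac12\ge\langle\chi,\xi'\rangle+n.
$$
This expression is $\hW$-equivariant, and $E(0,t_\nu0)=E_\nu$. Further, $E(\xi,\xi'')$ divides $E(\xi,\xi')E(\xi',\xi'')$, with equality if $\xi'$ lies on the segment $[\xi,\xi'']$.

We say that $\sum g_vv\in R\rtimes\hW$ has {\em type\/} $(\xi,\xi')$ if $g_v\in E(\xi,v\xi')R$ for all $v$. The product of elements of types $(\xi,\xi')$ and $(\xi',\xi'')$ has type $(\xi,\xi'')$. The polynomial $E(\xi,\xi')$ has type $(\xi,\xi')$. The element $G_\beta=D_\beta s_\beta$ has type $(\xi,\xi)$ if $\beta(\xi)=0$. The elements of $R\rtimes W$ have type $(0,0)$.

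Let $v$ be the shortest element of $Wt_\lambda W$. Then $v\in t_\nu W$ and $w\nu=\lambda$ for some $\nu\in P^\vee$, $w\in W$. Choose a generic point $\xi_0$ close to $0$ in the fundamental alcove, and a generic point $\xi_{\ell+1}$ close to $v0$ in the image of this alcove under $v$. The segment between them crosses the walls $\beta_1=0,\dots,\beta_\ell=0$, with $\beta_k>0$, at points $\xi_1,\dots,\xi_\ell$. It determines a reduced decomposition of $v$, for which $D_v=G_{\beta_1}\cdots G_{\beta_\ell}v$. Put
$$
g=E(\xi_0,\xi_1)\,G_{\beta_1}\,E(\xi_1,\xi_2)\cdots G_{\beta_\ell}\,E(\xi_\ell,\xi_{\ell+1})\,v.
$$
This element has type $(0,0)$. It lies in $\HH$, since it is obtained by inserting polynomials between the factors of $D_v$. The coefficient of $v$ in $g$ is $E_\nu$ times the coefficient of $v$ in $D_v$. All other elements of $\hW$ occurring in $g$ or $D_v$ are smaller than $v$, and hence lie in smaller double cosets.

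Define $c\in A$ by $c\eps=\eps\,w^{-1}(f)\,g\,\eps$. Since $\eps\,w^{-1}(f)\,g$ has type $(0,0)$, we have $c\in A(\WW)$. The only terms of the left factor $\eps$ that contribute to the coefficient of $z^\nu$ are those indexed by $W_\nu$, and $w^{-1}(f)E_\nu$ is $W_\nu$-invariant. So this coefficient equals $w^{-1}(f)E_\nu$ times the coefficient of $z^\nu$ in $\eps D_v\eps$. Both $\eps D_v\eps$ and $[\lambda,1]\eps$ are equal to the Demazure operator of the longest element of $Wt_\lambda W$. Applying $w$, we see that the leading term of $c$ is $fE_\lambda\hz^\lambda$.
\qed

It remains to translate the divisibility conditions into the chart. For a primitive $\chi\in P$ and $n>0$ put
$$
\Pi^\chi_n(y)=\prod_{(l\chi,m)\in\WW_\chi}\ \prod_{s=1}^{ln}(1-q^smy^l),
$$
and let $\Pi^\chi_n=1$ for $n\le0$. Then $\Pi^\chi_{n+n'}(y)$ divides $\Pi^\chi_n(y)\Pi^\chi_{n'}(q^ny)$ for all $n$, $n'$, with equality for $n,n'\ge0$. Therefore
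$$
\hD_\chi=\Bigl\{\sum f_\nu\hz^\nu\in\hD:\ f_\nu\in\Pi^\chi_{\langle\chi,\nu\rangle}(e^\chi)R\ \text{ for all }\nu\Bigr\}
$$
is a subring of $\hD$.

\begin{lemma}\label{ray}
If $\chi$ is primitive and dominant, then $\T\cap\hD_\chi=\T\cap\T_\chi$.
\end{lemma}

{\bf Proof:} Define levels by $\chi$, and omit the superscript of $\Pi$. As in \eqref{crit}, $\T\cap\T_\chi$ is spanned by the elements $\Pi_n(p^\chi)X^v$, where $n$ is the level of $X^v$. Let us show that they lie in $\hD_\chi$.

If $n\le0$, then by \eqref{triang} all terms of $X^v$ have nonpositive level, and there is nothing to check. If $n=1$, then Lemma~\ref{level}(ii) gives $p^\chi=e^\chi+(\text{terms of level}\le-1)$, and hence
$$
\Pi_1(p^\chi)X^v=\Pi_1(e^\chi)X^v+(\text{terms of level}\le0)\in\hD_\chi.
$$
Let $n>1$. Since $\chi$ is primitive, $v$ is a sum of $n$ vectors of level one. So $\Pi_n(p^\chi)X^v$ is, up to a power of $q$, a product of $n$ elements of the previous kind.

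Conversely, let $c\in\T\cap\hD_\chi$ have the leading term $f(p)x^\nu$, of level $n$. By \eqref{triang} and \eqref{coprime}, $f$ is divisible by $\Pi_n(e^\chi)$ in $\AA[P]$. So $f(p)x^\nu$ lies in $\T\cap\T_\chi$, and hence in $\hD_\chi$. Subtract it from $c$ and use induction on the number of terms.
\qed

{\bf Proof of Theorem~\ref{transfer}:} We have $E_\nu=\prod_\chi\Pi^\chi_{\langle\chi,\nu\rangle}(e^\chi)$, the product over the primitive $\chi$ with $\langle\chi,\nu\rangle>0$. No two of these weights are proportional, so the factors are pairwise coprime. Thus $A(\WW)=A\cap\bigcap_\chi\hD_\chi$, with $\chi$ running over all primitive weights. The multiset $\WW$ and the elements of $A$ are $W$-invariant, so $A\cap\hD_\chi$ depends only on the orbit of $\chi$. Hence it suffices to take $\chi$ dominant. Since $A\subset\T$, Lemma~\ref{ray} finishes the proof.
\qed

\section{Further directions}

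We close with three questions that are not answered here.

1. If \eqref{hyp} fails, then $\A(G,N)$ is a specialization of the upper cluster algebra that corresponds to $F\times\C^*$, and it is contained in $\U(\Sigma(G,N))$. We have not proved that this inclusion is an equality. The first case to consider is the adjoint representation with trivial $F$.

2. Cautis and Williams \cite{CW2} constructed a basis of $\A(G,N)$ formed by classes of simple Koszul-perverse sheaves. We do not address the categorical form of the conjecture. A first step would be to compare their basis with the theta functions of $\Sigma(G,N)$.

3. For the Cremmer--Gervais structure on $SL_3$, the cluster variables do not generate the upper cluster algebra \cite{GSV}. It would be interesting to describe the pairs $(G,N)$ for which $\A(G,N)$ is generated by those of its elements that are monomials in some chart.

\end{document}
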